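# Algebraic projectors and multiplicativity in the decomposition theorem for Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Corti–Hanamura motivic decomposition conjecture and the relative hard Lefschetz theorem for Chow motives for every Lagrangian fibration and every Ngô fibration with smooth quasi-projective total space. The fibres may be reducible or non-reduced, and the supports are arbitrary. We also prove that the perverse filtration of these fibrations is multiplicative at the level of sheaves. Using the hyper-Kähler SYZ theorem, we deduce Grothendieck's standard conjectures for every projective hyper-Kähler manifold with a nonzero isotropic divisor class, whatever its deformation type.

## 1. Introduction

Throughout, $f:X\to B$ is a surjective projective morphism with connected fibres between irreducible complex quasi-projective varieties. The variety $X$ is smooth of dimension $d$, and $\eta$ is an $f$-ample $\mathbb Q$-divisor class. Coefficients are rational unless indicated.

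Put $K=Rf_*\mathbb Q_X$. The decomposition and relative hard Lefschetz theorems [BBD] give
$$K[d]\simeq\bigoplus_{i,Z}I^i_Z[-i],\qquad \eta^i:I_Z^{-i}\xrightarrow{\sim}I_Z^i .$$
Here $Z$ runs over irreducible closed subsets of $B$, and $I_Z^i$ is the sum of the simple constituents of ${}^p\mathcal H^i(K[d])$ with support $Z$.

The relative correspondences $C^k=\mathrm{CH}_{d-k}(X\times_BX)$ form a graded ring $C$, which acts by morphisms $K\to K[2k]$ [CH]. Corti and Hanamura conjectured that the decomposition is induced by orthogonal idempotents of $C^0$. De Cataldo and Migliorini [dCM3] proved that the projectors on $H^*(X)$ given by Deligne's splitting [D2] are absolute Hodge, and motivated if $X$ is projective. They left their algebraicity open.

We consider two classes of maps.

* A **Lagrangian fibration** is a map $f$ such that $B$ is normal, $X$ has a holomorphic symplectic form $\sigma$, and the general fibre is Lagrangian. Every component of every fibre is then Lagrangian [Mat1], of dimension $n=d/2$.
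* An **Ngô fibration** is a map $f$ whose fibres all have dimension $n$, with an action of a smooth commutative group scheme $\mathcal G\to B$ with connected $n$-dimensional fibres. We require that the stabilizers be affine and that $\delta(z)\le\operatorname{codim}Z$ for every $Z$ and general $z\in Z$. Here $\delta(z)$ is the dimension of the affine part of $\mathcal G_z$.

**Theorem A.** *Let $f$ be a Lagrangian fibration or an Ngô fibration. More generally, let $f$ be semismall up to translations (Definition 2.1).*

1. *The diagonal is a sum of orthogonal idempotents $\pi_{i,Z}\in C^0$ such that $\pi_{i,Z}$ cuts out a summand $I_Z^i[-i]$ of $K[d]$. They can be chosen to induce Deligne's splitting, and refined according to the primitive decomposition. In particular, all the projectors of [dCM3] on $H^*(X)$ are algebraic.*
2. *For $i\ge0$, the correspondence $\pi_{i,Z}\,\eta^i\,\pi_{-i,Z}$ is an isomorphism of relative Chow motives $(X,\pi_{-i,Z})\to(X,\pi_{i,Z})(i)$.*
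3. *Every element of $C^0$ acting as zero on the perverse cohomology sheaves of $K$ is nilpotent. Any two systems $(\pi_{i,Z})$ as in (1) are conjugate in $C^0$.*

**Theorem B.** *Let $X$ be a projective hyper-Kähler manifold with a nonzero divisor class that is isotropic for the Beauville–Bogomolov form. Then the Lefschetz standard conjecture holds for $X$. Hence all the standard conjectures hold for $X$ and its powers.*

The hypothesis holds if $X$ has a Lagrangian fibration. By Meyer's theorem, it also holds if $X$ has Picard number at least $5$.

**Theorem C.** *Let $f$ be a Lagrangian fibration or an Ngô fibration, and put $P_iK={}^p\tau_{\le i+\dim B}K$. Then the cup product $P_iK\otimes P_jK\to K$ factors through $P_{i+j}K$. In particular, the perverse filtrations on $H^*(X)$ and on the cohomology of every fibre are multiplicative.*

Theorem B uses the hyper-Kähler SYZ theorem, proved in the recent preprints [EM] and [OAI]. Theorems A and C do not.

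### Previous results

*Motivic decompositions.* These were known for abelian schemes [DM, Kü], semismall maps [dCM1], certain families with Tate fibres [CDN], certain toroidal abelian fibrations [BFIM], and dualizable abelian fibrations such as compactified Jacobians of integral locally planar curves [MSY1]. Maulik, Shen and Yin also treated the $\mathrm{GL}_r$ Hitchin system [MSY2]. Even for that system, Theorem A(2) and the lifting of Deligne's splitting were left open [MSY2, Remark 0.3].

*Standard conjectures.* Voisin [Voi2] proved the Lefschetz conjecture in degree two for Lagrangian fibred hyper-Kähler manifolds, assuming SYZ. Ancona, Cavicchi, Laterveer and Saccà [ACLS] obtained all degrees when the relevant fibrations are Ngô fibrations with irreducible fibres. Hyperholomorphic sheaves give the conjecture for particular deformation types: $K3^{[n]}$ [CM], OG10 [HS], and generalized Kummer (see [WW] and its references).

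*Multiplicativity.* On global cohomology, this was known for compact hyper-Kähler manifolds [SY], for the $\mathrm{GL}_r$ Hitchin system [MS, HMMS], for $\mathrm{SL}_r$ [We], and for certain Prym fibrations [La]. At the level of sheaves, it was known for dualizable abelian fibrations [MSY1]. These are required to have full support and a Fourier–Mukai dual over the whole base. By the reduction in [dCMS], Theorem C also gives a new proof of $P=W$ for $\mathrm{GL}_r$.

The stronger conjecture that Lagrangian fibrations have a multiplicative *splitting* is stated in [MSY3] and proved there for compactified Jacobians. We do not prove it.

### Method

As in Ngô's support theorem [Ngô] and its extension to Lagrangian fibrations [dCKS], we use group actions on the fibres. For Theorem A, we lift the refined intersection form of a fibre [dCM2] to an algebraic cycle. We show that this cycle is algebraically equivalent to a combination of closed orbits, which are abelian varieties. So we need no information on the motive of the fibre itself. The gluing over the base is in the spirit of [Wi].

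Theorem B then follows the strategy of [Voi2, ACLS]. For Theorem C, we place the cup product in a derived category that records all local torus actions. There the obstruction group vanishes for degree reasons.

## 2. Translations of the fibres

For $z\in B$, write $F=f^{-1}(z)_{\rm red}$. Consider vector spaces of holomorphic vector fields, defined near $F$ and tangent to $F$, whose nonzero members have no zero on $F$. Let $\tau(z)$ be the largest dimension of such a space.

**Definition 2.1.** The map $f$ is *semismall up to translations* if, for every irreducible closed $Z\subset B$ and general $z\in Z$,
$$2\dim F+\dim Z-d\le\tau(z).$$

With $0$ on the right, this is the definition of a semismall map.

**Lemma 2.2.** *Ngô fibrations are semismall up to translations. So is $f$ whenever $B$ is normal, $X$ is holomorphic symplectic, and all fibres are isotropic. This includes Lagrangian fibrations.*

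*Proof.* Put $m=\dim Z$ and $r=\dim F$.

For an Ngô fibration, choose a complement in $\operatorname{Lie}\mathcal G_z$ to the Lie algebra of the affine part, and extend it to a space of local sections of $\operatorname{Lie}(\mathcal G/B)$. Its nonzero members give vertical vector fields without zeros on $F$, because stabilizers are affine. Thus $\tau(z)\ge n-\operatorname{codim}Z=2r+m-d$.

In the symplectic case, choose regular functions $h=(h_1,\dots,h_m)$ on an open subset of $B$ meeting $Z$, algebraically independent on $Z$. For general $z\in Z$, the point $h(z)$ is a regular value of $h\circ f$. The Hamiltonian vector fields of the $h_i\circ f$ are therefore linearly independent at every point of $F$.

Since $f_*\mathcal O_X=\mathcal O_B$, each $\xi$ in their span descends to a derivation $\bar\xi$ of $\mathcal O_B$. We have $df(\xi(x))=\bar\xi(z)$ for all $x\in F$. Take $x$ general in an $r$-dimensional component, and put $T=T_xF$. Then $T\subset T^\perp$, $\xi(x)\in T^\perp$ and $df(T)=0$. So the map $\xi\mapsto\bar\xi(z)$ has rank at most $\dim T^\perp/T=d-2r$. Its kernel has dimension at least $2r+m-d$. The fields in the kernel preserve the ideal $\mathfrak m_z\mathcal O_X$, so they are tangent to $F$. ∎

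For a connected algebraic group $G$, let $G_{\rm aff}$ be its largest connected affine subgroup, so that $G/G_{\rm aff}$ is an abelian variety. We use the following theorems of Rosenlicht; see [Br]. Every algebraic group has a largest subgroup $G_{\rm ant}$ with only constant regular functions. This subgroup is connected and commutative, and $G/G_{\rm ant}$ is affine. If $G$ is connected, then $G=G_{\rm ant}G_{\rm aff}$.

**Lemma 2.3.** *There is a connected commutative algebraic group $G$ acting on $F$ with affine stabilizers, such that $T_X|_F$ is $G$-linearized and $\dim G/G_{\rm aff}\ge\tau(z)$.*

*Proof.* Let $F_1\subset X$ be defined by the square of the ideal of $F$, and put $G_1=\operatorname{Aut}^0(F_1)$. This group acts on $F$ and on $\Omega_{F_1}|_F=\Omega_X|_F$.

By GAGA, a space of vector fields as in the definition of $\tau(z)$ maps to $\operatorname{Lie}G_1$. Every element of $\operatorname{Lie}(G_1)_{\rm aff}$ has a zero on $F$, by Borel's fixed point theorem. Hence $\dim G_1/(G_1)_{\rm aff}\ge\tau(z)$.

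Let $H$ be the stabilizer of a point. At any point $x$ fixed by $H_{\rm ant}$, this group acts trivially on each $\mathcal O_{F_1,x}/\mathfrak m_x^k$, since it has no nontrivial linear representations. Its fixed subscheme is therefore open, closed and nonempty. As $F_1$ is connected and the action is faithful, $H_{\rm ant}$ is trivial. So $H$ is affine. Take $G=(G_1)_{\rm ant}$. ∎

**Lemma 2.4.** *Let a connected commutative algebraic group $G$ act with affine stabilizers on a projective scheme $M$. Put $A=G/G_{\rm aff}$ and $g=\dim A$.*

1. *Every $G$-stable closed subvariety contains a point $x$ fixed by $G_{\rm aff}$. The orbit map $s_x:A\to M$ is finite, and $s_x^*:H^1(M)\to H^1(A)$ is surjective. In particular, stable subvarieties have dimension at least $g$, and those of dimension $g$ are the $s_x(A)$.*
2. *Suppose $M$ is smooth and connected. Then the maps $s_x$ are all homotopic. Moreover, there are $N\ge1$ and a morphism $q:M\to A$ with $q(tx)=q(x)+N\bar t$, where $\bar t$ is the image in $A$ of $t\in G$.*
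3. *Call a cycle on $M$ stable if it is algebraically equivalent to a $\mathbb Q$-combination of $G$-stable subvarieties. Chern classes of $G$-linearized bundles preserve stable cycles. The Segre class $s(D,M)$ of a $G$-stable closed subscheme $D$ is stable.*

*Proof.* (1) The point $x$ exists by Borel's theorem. Its stabilizer is affine and contains $G_{\rm aff}$, so it has finite image in $A$. Thus $s_x$ is finite.

Pull back an ample class $\ell$ by the action $G\times M\to M$. Its Künneth component in $H^1(G)\otimes H^1(M)$ defines a map $H_1(G)\to H^1(M)$. The composite with $s_x^*$ is the surjection $H_1(G)\to H_1(A)$, followed by the isomorphism $H_1(A)\to H^1(A)$ defined by the ample class $s_x^*\ell$. So $s_x^*$ is surjective.

(2) The map $\pi_1(G)\to\pi_1(A)$ is surjective. A splitting of it, extended $\mathbb R$-linearly to the Lie algebras, gives a continuous section $\kappa:A\to G$. The maps $a\mapsto\kappa(a)x$, for $x\in M$, are all homotopic, and they include the $s_x$.

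The Albanese map of $M$ is equivariant for a homomorphism $A\to\operatorname{Alb}M$, which has finite kernel by (1). Poincaré reducibility gives $q$. This is the Nishi–Matsumura construction.

(3) We first show that $c_1(L)\cap[V]$ is stable for a stable subvariety $V$ and a linearized line bundle $L$. By the projection formula, we may replace $V$ by an equivariant resolution. We may then replace it by a connected component of the finite étale cover $\{(x,a)\in V\times A:q(x)=Na\}$.

Now $V$ maps equivariantly to $A$. So $V=G\times^{G_{\rm aff}}V_0$ with $V_0$ smooth, projective and connected, and $G$-linearized bundles on $V$ correspond to $G_{\rm aff}$-linearized bundles on $V_0$. The variety $V_0$ has a linearized ample bundle. We can therefore write $L=L_1\otimes L_2^{-1}$, where each $L_i$ is linearized and $H^0(V_0,L_i)\ne0$.

By the Lie–Kolchin theorem, $H^0(V_0,L_i)$ contains a $G_{\rm aff}$-eigenvector. It gives a nonzero $G$-invariant section of $L_i\otimes N_i$ on $V$, where $N_i$ is pulled back from the line bundle on $A$ associated with a character of $G_{\rm aff}$. That bundle is translation invariant, hence algebraically trivial. The divisor of the section has $G$-stable components. This proves the claim for line bundles.

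Chern classes of a bundle $E$ are polynomials in its Segre classes, which are push-forwards of powers of $c_1(\mathcal O(1))$ from $\mathbb P(E)$. The class $s(D,M)$ is obtained in the same way from the projective completion of the normal cone. Both are projective $G$-schemes with affine stabilizers and linearized $\mathcal O(1)$. All these operations respect algebraic equivalence [Fu, §10.3], so (3) follows. ∎

## 3. Proof of Theorem A

We use three known results on an abelian variety $A$ of dimension $g$ and on Chow motives over $\mathbb C$.

* The Künneth projectors of $A$, and some isomorphisms $H^{g+i}(A)\to H^{g-i}(A)$, are algebraic (Lieberman; see [Kl]).
* A homologically trivial endomorphism of a finite sum of copies of the Chow motive $h(A)$ is nilpotent [Ki].
* An endomorphism of a Chow motive that is algebraically equivalent to zero is nilpotent [Voe, Voi1].

Put $I_Z=\bigoplus_iI_Z^i$. An element $\gamma\in C^k$ induces an endomorphism $\operatorname{gr}_Z\gamma$ of $I_Z$ of degree $2k$. We call $(\operatorname{gr}_Z\gamma)_Z$ the *symbol* of $\gamma$. Taking symbols is a ring homomorphism.

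We say that $\gamma$ is *supported over* a closed set $T\subset B$ if it vanishes over $B\setminus T$. Equivalently, it comes from a cycle on $f^{-1}T\times_Tf^{-1}T$. In that case $\operatorname{gr}_Z\gamma=0$ for $Z\not\subset T$.

### 3.1. One support at a time

**Proposition 3.1.** *Suppose $f$ is semismall up to translations, and let $Z\subset B$ be irreducible and closed.*

(a) *The projectors of $I_Z$ onto the $I^i_Z$, and the inverses of $\eta^i:I_Z^{-i}\to I_Z^i$ extended by zero, have the form $\operatorname{gr}_Z\gamma$ with $\gamma$ homogeneous and supported over $Z$.*

(b) *If $\gamma\in C^0$ is supported over $Z$ and $\operatorname{gr}_Z\gamma=0$, then a power of $\gamma$ is supported over a proper closed subset of $Z$.*

*Proof.* **Step 1: set-up.** Since cycles extend by closure, we may replace $B$ by any open subset meeting $Z$. Let $m=\dim Z$, and let $i_Z:Z\to B$ be the inclusion. After shrinking $B$, we may assume the following.

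* Every support of $K$ contains $Z$, and $i_Z^*K$ and $i_Z^!K$ have locally constant cohomology.
* There is a map $h:B\to\mathbb A^m$ such that $h|_Z$ is étale and $h\circ f$ is smooth.
* The functorial resolution of the reduced fibre over the generic point of $Z$ spreads out to a smooth projective family $W\to Z$, with a map $\nu:W\to X$ onto $f^{-1}Z$.

Let $k_0\subset\mathbb C$ be a countable algebraically closed field of definition of these data and of any given cycles. Choose $z\in Z(\mathbb C)$ generic over $k_0$ and satisfying the inequality of Definition 2.1. Let $F$ be its reduced fibre and $r=\dim F$.

Functorial resolution commutes with field extensions and smooth morphisms [Ko, Chapter 3]. So $\widetilde F=W_z$ is the functorial resolution of $F$, and the group $G$ of Lemma 2.3 acts on it. Put $A=G/G_{\rm aff}$. Then
$$g:=\dim A\ \ge\ 2r+m-d. \tag{1}$$

**Step 2: the symbol at $z$.** Let $V$ be the image of
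$$\mathcal H^*(i_Z^!K)_z\longrightarrow\mathcal H^*(i_Z^*K)_z=H^*(F). \tag{2}$$
For an intersection complex whose support strictly contains $Z$, the restriction $i_Z^*$ lies in degrees $<-m$, and $i_Z^!$ lies in degrees $>-m$. Such summands contribute nothing to $V$. Thus $V=\bigoplus V^i$, where $V^i\subset H^{i+d-m}(F)$ is the stalk of the local system $I^i_Z[-m]$. The ring $C$ acts on $V$ through $\operatorname{gr}_Z$.

The slice $S=(h\circ f)^{-1}(h(z))$ is smooth of dimension $d-m$. In degree $c$, the map (2) is the morphism of mixed Hodge structures
$$H_{2(d-m)-c}(F)(m-d)=H_F^c(S)\to H^c(F).$$
Its source has weights $\ge c$ and its target has weights $\le c$, so its image is pure.

The kernel of $H^c(F)\to H^c(\widetilde F)$ is the part of weight $<c$ [D1, 8.2.5]. Dually, $H_*(\widetilde F)$ maps onto the lowest weight part of $H_*(F)$. By strictness, push-forward and pull-back along $\nu$ give a surjection and an injection
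$$p:H^*(\widetilde F)\twoheadrightarrow V,\qquad j:V\hookrightarrow H^*(\widetilde F).$$
Both are stalks of morphisms of local systems on $Z$.

Regard $\nu_*$ and $\nu^*$ as correspondences over $B$, and put $\iota=\nu^*\nu_*\in\mathrm{CH}_*(W\times_ZW)$. For $\alpha\in\mathrm{CH}_*(W\times_ZW)$ we have, in cohomology,
$$\iota_z=jp,\qquad \operatorname{gr}_Z(\nu_*\alpha\nu^*)_z=p\,\alpha_z\,j. \tag{3}$$

**Step 3: the cycle $\iota_z$.** By definition, $\iota$ is the push-forward of the refined intersection $\Delta_X^![W\times W]$. Both $X$ and $W$ are smooth over $\mathbb A^m$. The commutativity and functoriality of Gysin maps [Fu, §§6.4–6.5] therefore give $\iota_z=\Delta_S^![\widetilde F\times\widetilde F]$.

Let $\widetilde F_a$ be the components of $\widetilde F$, of dimensions $r_a$. The normal bundle of $S$ in $X$ is trivial. By [Fu, Proposition 6.1], the part of $\iota_z$ on $\widetilde F_a\times\widetilde F_b$ is
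$$\Big\{c(T_X)\cap s\big(\widetilde F_a\times_F\widetilde F_b,\ \widetilde F_a\times\widetilde F_b\big)\Big\}_{r_a+r_b+m-d}.$$

By Lemma 2.4(3), this cycle is stable for the diagonal action of $G$. By (1), its dimension is at most $g$. Lemma 2.4(1) now gives
$$\iota_z\ \sim_{\rm alg}\ \sum_{l=1}^L c_l\,(s'_l)_*\,s_l^*,\qquad c_l\in\mathbb Q, \tag{4}$$
where $s_l,s'_l:A\to\widetilde F$ are orbit maps into components of dimension $r$. The sum is empty unless equality holds in (1).

**Step 4: proof of (b).** Push-forward along a proper surjection is onto on rational Chow groups. So $\gamma=\nu_*\alpha\nu^*$ for some $\alpha\in\mathrm{CH}_d(W\times_ZW)$. We choose $k_0$ and $z$ after $\alpha$. By (3), $p\alpha_zj=0$, so $\iota_z\alpha_z\iota_z$ is homologically trivial.

Write the right side of (4) as $vu$, with $u=(s_l^*)_l$ and $v=(c_l(s'_l)_*)_l$. Then $u\alpha_zv$ is an endomorphism of $h(A)^{\oplus L}$. Its cube
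$$u\alpha_z\,(vu\,\alpha_z\,vu)\,\alpha_zv$$
is homologically trivial. By Kimura's theorem, $u\alpha_zv$ is nilpotent, and hence so is $vu\alpha_z$.

By (4), a power of the endomorphism $\iota_z\alpha_z$ of $h(\widetilde F)$ is algebraically trivial. By the Voevodsky–Voisin theorem, $(\iota_z\alpha_z)^N=0$ for some $N$.

Extension of the ground field is injective on rational Chow groups, and $z$ is generic over $k_0$. So $(\iota\alpha)^N$ vanishes over a dense open subset of $Z$. Since $\gamma^{N+1}=\nu_*\alpha(\iota\alpha)^N\nu^*$, this proves (b).

**Step 5: proof of (a).** We may assume $V\ne0$, so that equality holds in (1). Choose one orbit map $s_a$ into each of the $e$ components of dimension $r$. Now let
$$u=(s_a^*):H^*(\widetilde F)\to H^*(A)\otimes\mathbb Q^e,\qquad v=(s_{a*}):H^*(A)\otimes\mathbb Q^e\to H^*(\widetilde F).$$
Orbit maps into the same component are homotopic. So (3) and (4) give $jp=v(1\otimes c)u$ for a rational $e\times e$ matrix $c$.

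Lemma 2.4(2) gives maps $q_a:\widetilde F_a\to A$ such that $q_as_a$ is an isogeny followed by a translation. Hence there are algebraic correspondences $u',v'$ with $uu'=1$ and $v'v=1$ in cohomology. It follows that
$$v'j:V\xrightarrow{\sim}H^*(A)\otimes\operatorname{im}c .$$
Since $v$ raises degrees by $2(r-g)$ and $g=2r+m-d$, this isomorphism takes $V^i$ to $H^{g+i}(A)\otimes\operatorname{im}c$.

Choose a matrix $c'$ with $cc'c=c$. For an algebraic self-correspondence $\theta$ of $A$, put $\alpha=u'(\theta\otimes c')v'$. Then
$$j(p\alpha j)p=v(\theta\otimes c)u,$$
so $p\alpha j$ corresponds to $\theta\otimes1$ under $v'j$.

The operators $p\alpha j$, with $\alpha$ any algebraic class on $\widetilde F\times\widetilde F$, form a subalgebra of $\operatorname{End}V$, by (3). We have just shown that it contains the projectors onto the $V^i$ and some isomorphisms $V^i\to V^{-i}$. It contains $\eta$, by the projection formula. By the Cayley–Hamilton theorem, it contains the inverse of $\eta^i:V^{-i}\to V^i$.

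It remains to spread out. Let $p\alpha j$ be the stalk of one of the required endomorphisms of $I_Z$. Up to algebraic equivalence, $\alpha$ is defined over the algebraic closure of $k_0(z)$. So it extends to a cycle over a connected finite étale cover $Z'$ of an open neighbourhood of $z$ in $Z$. The resulting endomorphism of the pulled-back local system is the required one at one point of $Z'$, hence everywhere. Push the cycle forward to $W\times_ZW$, divide by the degree of the cover, and apply (3). Finally, take the homogeneous component of the appropriate degree. ∎

### 3.2. Gluing

Let $\mathfrak n\subset C^0$ be the ideal of elements with zero symbol, and let $\gamma\in\mathfrak n$. Choose a minimal closed set $T$ over which some power of $\gamma$ is supported. If $T\neq\emptyset$, let $Z$ be a component of $T$, and remove the other components from $B$. Proposition 3.1(b) shows that a higher power of $\gamma$ is supported over a smaller closed set, a contradiction. Thus **every element of $\mathfrak n$ is nilpotent.**

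Next, the projector $1_Z$ of $\bigoplus_{Z'}I_{Z'}$ onto $I_Z$ is a symbol. Indeed, Proposition 3.1(a) gives a symbol that is the identity on $I_Z$ and zero on $I_{Z'}$ for $Z'\not\subset Z$. Multiply it by $1-\sum_{Z'\subsetneq Z}1_{Z'}$, which is a symbol by induction on $\dim Z$. Multiplying by $1_Z$, we see that each operator in Proposition 3.1(a), extended by zero to the other supports, is a symbol.

A finite complete system of orthogonal idempotents lifts modulo a nil ideal. This gives the $\pi_{i,Z}$. If $(\pi'_{i,Z})$ is another lift, then $\sum\pi'_{i,Z}\pi_{i,Z}$ lies in $1+\mathfrak n$. It is therefore invertible, and it conjugates one system to the other. This proves (3) and the first assertion of (1).

For (2), put $x=\pi_{i,Z}\eta^i\pi_{-i,Z}$. Choose $y\in\pi_{-i,Z}C^{-i}\pi_{i,Z}$ with the inverse symbol. Then $yx-\pi_{-i,Z}$ and $xy-\pi_{i,Z}$ are nilpotent, so $x$ is an isomorphism.

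### 3.3. Deligne's splitting

Let $\mathrm{Pr}_Z^{-a}\subset I_Z^{-a}$ be the kernel of $\eta^{a+1}$, so that $I_Z=\bigoplus_{0\le j\le a}\eta^j\mathrm{Pr}_Z^{-a}$. The projectors of this decomposition, and the inverses of $\eta^j:\mathrm{Pr}_Z^{-a}\to\eta^j\mathrm{Pr}_Z^{-a}$, are noncommutative polynomials in $\eta$ and the operators of Proposition 3.1(a).

Lift them to a complete system of orthogonal idempotents $e_{a,j,Z}\in C^0$ and to elements $\lambda_{a,j,Z}\in e_{a,0,Z}C^{-j}e_{a,j,Z}$. Let $\pi_s$ be the sum of the $e_{a,j,Z}$ with $2j-a=s$. Let $\lambda_s\in\pi_{-s}C^{-s}\pi_s$ lift the inverse of $\eta^s$.

Say that a morphism to a shift of $K$ has *level $\le s$* if it factors through the same shift of ${}^p\tau_{\le d+s}K$. Deligne's splitting [D2, Proposition 2.4] is characterized as follows. Each primitive summand $\mathrm{Pr}_Z^{-a}$ has a unique lift $\phi$ to $K$ such that $\eta^s\phi$ has level $\le s-1$ for all $s>a$. The summand $\eta^j\mathrm{Pr}_Z^{-a}$ is then lifted by $\eta^j\phi$. On cohomology this is the splitting used in [dCM3].

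We construct $\phi$ as a correspondence. Start with $\phi=e_{a,0,Z}$. By primitivity, $\eta^{a+1}\phi$ has level $\le a+1$. For $s=a+1,a+2,\dots$, suppose that $\eta^s\phi$ has level $\le s$, and replace $\phi$ by
$$\phi-\lambda_s\eta^s\phi .$$
This does not change the symbol of $\phi$. Afterwards $\eta^s\phi$ has level $\le s-1$, so $\eta^{s+1}\phi$ has level $\le s+1$. For $s'<s$, the change in $\eta^{s'}\phi$ has level $\le2s'-s\le s'-1$, so the earlier conditions persist. After finitely many steps we obtain $\phi_{a,Z}\in C^0e_{a,0,Z}$ inducing Deligne's lift.

The element
$$\Phi=\sum_{a,j,Z}\eta^j\phi_{a,Z}\lambda_{a,j,Z}\in C^0$$
has symbol $1$, so it is invertible. The idempotents $e'_{a,j,Z}=\Phi e_{a,j,Z}\Phi^{-1}$ induce Deligne's splitting with its primitive refinement. This completes the proof of Theorem A. ∎

We record that $e'_{a,0,Z}\lambda_{a,j,Z}e'_{a,j,Z}$ induces the inverse of $\eta^j$ between the corresponding summands.

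## 4. Proof of Theorem B

In this section $X$ is a projective hyper-Kähler manifold of dimension $2n$, $q$ is its Beauville–Bogomolov form, and $h$ is an ample class. The SYZ theorem [EM, OAI] states that on a compact hyper-Kähler manifold, every nef line bundle with nonzero isotropic class is semiample, and so defines a Lagrangian fibration. The following consequence is standard; compare [Voi2, Mat2].

**Lemma 4.1.** *Let $\beta$ be a rational divisor class with $q(\beta)=0$ and $q(\beta,h)>0$. There are a projective hyper-Kähler manifold $X'$, a Lagrangian fibration $X'\to B$, and a graded ring isomorphism $\Gamma:H^*(X)\to H^*(X')$ with the following properties. Both $\Gamma$ and $\Gamma^{-1}$ are algebraic, $\Gamma$ preserves the positive cone, and $\Gamma\beta$ is the pull-back of an ample class on $B$.*

*Proof.* We may take $\beta$ integral. Reflections in prime divisors $E$ with $q(E)<0$ are integral monodromy operators preserving the Hodge structure [Mar, §6]. Replace $\beta$ by an element of its orbit under these reflections that minimizes the positive integer $q(\beta,h)$. Then $q(\beta,E)\ge0$ for all prime divisors $E$. So $\beta$ lies in the closure of the birational Kähler cone [Hu].

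A very general deformation of $(X,\beta)$ is non-projective, and $\beta$ is nef on it [Mat2, §3]. By SYZ and semicontinuity, a multiple of $\beta$ is effective on $X$. An effective class in the closure of the birational Kähler cone becomes nef on a birational projective hyper-Kähler manifold $X'$ [MZ, Theorem 1.2]. By SYZ, it defines a Lagrangian fibration there.

The resulting isometry $H^2(X)\to H^2(X')$ is a parallel transport operator preserving Hodge structures. By the theorems of Verbitsky and Huybrechts [Mar, Theorems 2.2 and 3.2], it is induced by a cycle $\Gamma$ that is a limit of graphs of isomorphisms. This cycle induces a ring isomorphism, whose inverse is induced by the transposed cycle. ∎

*Proof of Theorem B.* We must show that the lowering operator $\Lambda_h$ of the $\mathfrak{sl}_2$-triple of $h$ is algebraic [Kl].

Deform $X$, keeping $h$ and the given isotropic class of type $(1,1)$. The very general member of this projective family has Picard number two. The class of $\Lambda_h$ is flat, and algebraicity is preserved by specialization. So we may assume that
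$$\mathrm{NS}(X)_{\mathbb Q}=\langle\beta,\eta\rangle,\qquad q(\beta)=q(\eta)=0,\qquad h=\beta+\eta .$$

The Looijenga–Lunts–Verbitsky algebra of $X$ is $\mathfrak{so}(H^2(X)\oplus U)$, where $U$ is a hyperbolic plane [LL]. Its subalgebra $\mathfrak{so}(\langle\beta,\eta\rangle\oplus U)$ is $\mathfrak{sl}_2\times\mathfrak{sl}_2$. This gives commuting triples $(L_\beta,H_\beta,\Lambda_\beta)$ and $(L_\eta,H_\eta,\Lambda_\eta)$, where $L$ denotes cup product and $H_\beta+H_\eta=k-2n$ on $H^k(X)$. Thus $\Lambda_h=\Lambda_\beta+\Lambda_\eta$. By symmetry, it suffices to prove that $\Lambda_\eta$ is algebraic.

By Lemma 4.1, we may assume that $\beta$ is the pull-back of an ample class under a Lagrangian fibration $f:X\to B$. An ample class on $X$ is a positive combination of $\beta$ and $\eta$, so $\eta$ is $f$-ample.

As in [SY], the operator $H_\eta$ splits the perverse filtration. Indeed, the hard Lefschetz theorem for the perverse cohomology sheaves on $B$ [dCM2] says that
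$$W^j=\bigoplus_kP_{k-n-j}H^k(X)$$
is the monodromy filtration of $L_\beta$. So $W^j$ is the sum of the eigenspaces of $H_\beta$ with eigenvalue $\ge j$. Equivalently, $P_{n+i}H^*(X)$ is the sum of the eigenspaces of $H_\eta$ with eigenvalue $\le i$.

A primitive class in $\operatorname{Gr}^P_{n-a}H^*(X)$ has a unique lift $y$ with $\eta^sy\in P_{n+s-1}$ for all $s>a$ [dCM3, §1.3.4]. Its lift to a lowest weight vector for $(L_\eta,H_\eta,\Lambda_\eta)$ has this property, since that vector is killed by $\eta^{a+1}$. Hence Deligne's splitting is the Lefschetz decomposition of this triple.

For such a vector $y$, we have $\Lambda_\eta(\eta^jy)=j(a-j+1)\eta^{j-1}y$. By §3.3, the projectors onto these summands and the inverses of the $\eta^j$ are algebraic. So $\Lambda_\eta$ is algebraic.

The Lefschetz conjecture is stable under products, and in characteristic zero it implies the other standard conjectures [Kl]. ∎

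## 5. Proof of Theorem C

In this section all fibres of $f$ have dimension $n$, and $b=\dim B$. Sheaves are taken in the classical topology.

### 5.1. Local torus actions

A *system of tori* consists of two pieces of data:

* an algebraically constructible sheaf $\Lambda$ on $B$ whose stalks are free abelian groups of finite rank;
* for each semialgebraic open $U\subset B$, a continuous fibre-preserving action of the compact torus $T(U)=\Lambda(U)\otimes\mathbb R/\mathbb Z$ on $f^{-1}U$, compatible with restriction.

Taking orbits of circles gives maps $o_z:\Lambda_z\to H_1(f^{-1}(z))$. We call the system *large* if, for every irreducible closed $Z$ and general $z\in Z$,
$$\operatorname{rank}o_z\ge2(n-\operatorname{codim}Z). \tag{5}$$

**Lemma 5.1.** *Ngô fibrations and Lagrangian fibrations have large systems of tori.*

*Proof.* For an Ngô fibration, let $\Lambda$ be the kernel of the exponential map $\operatorname{Lie}(\mathcal G/B)\to\mathcal G$ on local holomorphic sections. This is the sheaf of first homology groups of the fibres of $\mathcal G$. It is constructible, being the direct image with compact supports of $\mathbb Z$ in degree $2n-1$. The tori act through the exponential map. Lemma 2.4(1), applied to $\mathcal G_z$, gives $\operatorname{rank}o_z\ge2(n-\delta(z))$.

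For a Lagrangian fibration, take $\Lambda=R^1f_*\mathbb Z$. Let $\omega$ be a Kähler form on $X$ with integral class. Represent a local section of $\Lambda$ by a closed real $1$-form $\alpha$ on $f^{-1}U$. A general fibre $X_y$ is a complex torus. The Poincaré dual of $\alpha\omega^{n-1}|_{X_y}$ is a lattice vector of this torus, and so defines a vertical holomorphic vector field $\xi_\alpha$ over the smooth locus of $f$.

We claim that $\xi_\alpha$ extends to $f^{-1}U$. The current
$$\theta_\alpha=f_*(\sigma\wedge\alpha\wedge\omega^{n-1})$$
on $U_{\rm reg}$ is closed and of type $(1,0)$, so it is a holomorphic $1$-form. Let $\tilde v$ be a lift along $X_y$ of a vector $v\in T_yB$. Since $\sigma|_{X_y}=0$,
$$\theta_\alpha(v)=\pm\int_{X_y}\sigma(\tilde v,\cdot)\wedge\alpha\wedge\omega^{n-1}=\pm\sigma(\tilde v,\xi_\alpha).$$
Thus $\xi_\alpha$ is $\sigma$-dual to $\pm f^*\theta_\alpha$, and it extends over $U_{\rm reg}$. The preimage of $B_{\rm sing}$ has codimension at least two, so $\xi_\alpha$ extends to $f^{-1}U$.

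By continuity, the fields $\xi_\alpha$ are vertical and commute. They are complete because $f$ is proper. Their time-one flows are the identity on a dense open set, hence everywhere. This defines the torus actions.

Now take $\alpha,\alpha'\in H^1(F)$, where $F$ is the reduced fibre over $z$. Moving an orbit to a nearby smooth fibre gives
$$\langle o_z(\alpha),\alpha'\rangle=\pm\int_{X_y}\alpha\alpha'\omega^{n-1}=\pm\sum_am_a\int_{\widetilde F_a}\alpha\alpha'\omega^{n-1}.$$
Here $\sum m_aF_a$ is a nonzero effective limit of smooth fibres, and $\widetilde F_a$ is the functorial resolution of the component $F_a$.

By the Hodge–Riemann relations, each term gives a semipositive Hermitian form on the $(1,0)$-part of $\operatorname{Gr}_1^WH^1(F)$. Its radical is the kernel of restriction to $\widetilde F_a$. So for any $a$ with $m_a>0$, the rank of $o_z$ is at least the rank of $H^1(F)\to H^1(\widetilde F_a)$.

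Take $G$ as in Lemma 2.3 and an orbit map $A\to\widetilde F_a\to F$. Lemma 2.4(1), applied to $F$, shows that this rank is at least $2\dim A\ge2\tau(z)$. By Lemma 2.2, $\tau(z)\ge\dim Z=n-\operatorname{codim}Z$. ∎

Theorem C is therefore a consequence of the following statement.

**Theorem 5.2.** *If all fibres of $f$ have dimension $n$ and $f$ has a large system of tori, then the cup product $P_iK\otimes P_jK\to K$ factors through $P_{i+j}K$.*

### 5.2. Two degree bounds

Write $K\simeq\bigoplus K_i$, with $K_i={}^p\mathcal H^{i+b}(K)[-i-b]$. For $i\le n$, relative hard Lefschetz gives $K_{2n-i}\simeq K_i[-2(n-i)]$. The stalks of $K$ vanish above degree $2n$. Hence, for all $i$,
$$\mathcal H^c(K_i)\ne0\ \Longrightarrow\ c\le2i. \tag{6}$$

By noetherian induction, choose a finite filtration of $B$ by closed subsets whose successive differences $S$, the strata, are smooth and connected and have two properties. First, $\Lambda$ and the cohomology sheaves of $i_S^*K$ and $i_S^!K$ are locally constant on $S$. Second, $\operatorname{rank}o_z\ge2(n-e)$ for all $z\in S$, where $e=\operatorname{codim}S$.

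By Verdier duality, $\mathcal H^c(i_S^!K_k)$ is dual to $\mathcal H^{2(n+e)-c}(i_S^*K_{2n-k})$. So (6) gives
$$\mathcal H^c(i_S^!K_k)\ne0\ \Longrightarrow\ c-2k\ge-2(n-e). \tag{7}$$
The torus actions will remove the error term $2(n-e)$.

### 5.3. The equivariant obstruction

Let $\mathcal E$ and $\mathcal K$ be the sheafifications of
$$U\mapsto C_{-*}(T(U)),\qquad U\mapsto C^*(f^{-1}U),$$
using normalized singular chains and cochains. The complex $\mathcal K$ represents $K$. With the shuffle product, $\mathcal E$ is a sheaf of graded-commutative dg algebras in degrees $\le0$, and $\mathcal K$ is a dg module over it. The sheaf $\mathcal E$ is locally constant on strata, with stalk $C_{-*}(\Lambda_z\otimes\mathbb R/\mathbb Z)$.

The shuffle map is a morphism of coalgebras for the Alexander–Whitney coproduct [EiM, §17]. Hence the coproduct $\mathcal E\to\mathcal E\otimes\mathcal E$ is a map of dg algebras, and the cup product $\mathcal K\otimes\mathcal K\to\mathcal K$ is $\mathcal E$-linear.

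Introduce a variable $t$ of degree $0$ and *weight* $1$. Form the Rees algebra of the standard truncations,
$$\mathcal R=\bigoplus_{w\in\mathbb Z}(\tau_{\le w}\mathcal E)\,t^w\subset\mathcal E[t^{\pm1}].$$
Let $D(\mathcal R)$ be the derived category of sheaves of weight-graded dg $\mathcal R$-modules.

The usual recollement functors for open and closed subsets exist on $D(\mathcal R)$. They commute with forgetting the module structure: the forgetful functor has the exact left adjoint $\mathcal R\otimes_{\mathbb Q}-$, so it preserves K-injective complexes.

On a stratum $S$, any module $N=\bigoplus N_w$ has the submodule $\bigoplus_w\tau_{\le w+b-\dim S}N_w$. These truncations define a t-structure on each stratum. Glue them by [BBD, 1.4.10], and truncate the module $\mathcal K[t^{\pm1}]$. We obtain a morphism
$$\mathcal K[t^{\pm1}]\to Q\quad\text{in }D(\mathcal R)$$
whose weight $w$ part is $K\to{}^p\tau_{>w+b}K$.

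Apply the same construction on $B\times B$ to the $\mathcal E\boxtimes\mathcal E$-module $\mathcal K\boxtimes\mathcal K$, this time keeping the lower truncation. Restrict it to the diagonal $\Delta$, and restrict scalars along the coproduct. We obtain a morphism in $D(\mathcal R)$
$$M\to(\mathcal K\otimes\mathcal K)[t^{\pm1}],\qquad M_w=\Delta^*\,{}^p\tau_{\le w+2b}(K\boxtimes K)\simeq\bigoplus_{i+j\le w}K_i\otimes K_j .$$

The cup product now defines a morphism $M\to Q$ in $D(\mathcal R)$. The map $P_iK\otimes P_jK\to K\otimes K$ factors through $M_{i+j}$. So Theorem 5.2 follows once we prove
$$\operatorname{Hom}_{D(\mathcal R)}(M,Q)=0. \tag{8}$$

### 5.4. Reduction to a point

By the recollement triangles, it suffices to prove $\operatorname{Hom}(i_S^*M,i_S^!Q)=0$ for each stratum $S$. For this it suffices that the weight zero part of $R\mathcal Hom_{\mathcal R}(i_S^*M,i_S^!Q)$ have no cohomology sheaves in degrees $\le0$.

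Fix $z\in S$ and a small ball $U\subset S$ around it. On $U$, the sheaf $\mathcal R$ is constant, with value $R=\mathcal R_z$. Put
$$M_U=R\Gamma(U,i_S^*M),\qquad Q_U=R\Gamma(U,i_S^!Q).$$
The cohomology sheaves of $i_S^*M$ and $i_S^!Q$ are constant on $U$, and their degrees are bounded independently of the weight. So $i_S^*M|_U$ is quasi-isomorphic, as a module, to the constant sheaf with value $M_U$. By adjunction, we must show
$$\operatorname{Hom}_{D(R)}(M_U,Q_U[k])=0\qquad(k\le0).$$

The algebra $R$ lies in degrees $\le0$, and $H^0(R)=\mathbb Q[t]$. Standard truncation gives a finite filtration of $M_U$ with subquotients $H^c(M_U)[-c]$, on which $R$ acts through $\mathbb Q[t]$.

Each $H^c(M_U)$ is the Rees module of a finite filtration on a finite-dimensional vector space, so it is free over $\mathbb Q[t]$. By (6), its generators have weights $w$ with $c\le2w$. It therefore suffices to prove the following lemma.

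**Lemma 5.3.** *The cohomology of $R\mathrm{Hom}_R(\mathbb Q[t],Q_U)$ in degree $c$ and weight $w$ vanishes unless $c\ge2w+2$.*

*Proof.* Let $\rho=\operatorname{rank}o_z$. Choose $\lambda_1,\dots,\lambda_s\in\Lambda_z$ forming a rational basis, with $o_z(\lambda_1),\dots,o_z(\lambda_\rho)$ linearly independent.

View each $\lambda_a$ as a loop in the torus, and so as a singular $1$-cycle. Then $\partial_a=\lambda_at^{-1}\in R$ has degree $-1$ and weight $-1$. The homology ring of a torus is an exterior algebra, so
$$\textstyle\bigwedge(\partial_1,\dots,\partial_s)[t]\to R$$
is a quasi-isomorphism of dg algebras.

Replace $Q_U$ by a truncation that is bounded below. The Koszul resolution identifies the complex in the lemma with
$$\Big(Q_U[u_1,\dots,u_s],\ d+\sum_au_a\partial_a\Big),$$
where each $u_a$ has degree $2$ and weight $1$. Filter by polynomial degree in the $u_a$; this filtration is finite in each cohomological degree. It then suffices to prove the bound for the cohomology of
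$$\Big(H[u_1,\dots,u_s],\ \sum_au_a\partial_a\Big),\qquad H=H^*(Q_U). \tag{9}$$

Put $N=\mathcal H^*(i_S^!K)_z$, with its perverse filtration. The decomposition theorem gives $H=\bigoplus_w(N/P_wN)\,t^w$. By (7), a nonzero element of $H$ of degree $c$ and weight $w$ satisfies
$$c-2w-2\ge-2(n-e). \tag{10}$$

Choose $\alpha_1,\dots,\alpha_\rho\in H^1(f^{-1}(z))$ dual to $o_z(\lambda_1),\dots,o_z(\lambda_\rho)$. These classes extend over a neighbourhood of $z$. Cup product with $\alpha_a$ is a morphism $K\to K[1]$ there, so it sends $P_wN$ into $P_{w+1}N$. Thus $\epsilon_a=\alpha_at$ is an operator on $H$ of degree $1$ and weight $1$.

The loop $\lambda_a$ is primitive for the coproduct, so it acts as a derivation of the cup product. After normalizing signs, we have for $a,a'\le\rho$
$$\partial_a\epsilon_{a'}+\epsilon_{a'}\partial_a=\delta_{aa'}.$$
The $\partial_a$ anticommute among themselves, and so do the $\epsilon_a$. These Clifford relations give a form of Ngô's freeness:
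$$H\simeq\textstyle\bigwedge(\epsilon_1,\dots,\epsilon_\rho)\otimes H',\qquad H'=\bigcap_{a\le\rho}\ker\partial_a .$$

Let $v\in H'$ be nonzero, of degree $c$ and weight $w$. Then $\epsilon_1\cdots\epsilon_\rho v$ is nonzero, of degree $c+\rho$ and weight $w+\rho$. Applying (10) to it gives
$$c-2w-2\ \ge\ \rho-2(n-e)\ \ge\ 0 .$$

The complex $\big(H[u_1,\dots,u_\rho],\sum_{a\le\rho}u_a\partial_a\big)$ is a Koszul complex with cohomology $H'$. Filter (9) by degree in the remaining variables. As a bigraded vector space, its cohomology is then a subquotient of $H'[u_{\rho+1},\dots,u_s]$. Multiplication by $u_a$ does not change $c-2w$, so the bound $c\ge2w+2$ holds throughout. ∎

This proves (8), and with it Theorem 5.2 and Theorem C. ∎
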